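\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\wh}{\widehat}
\newcommand{\e}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\numberwithin{equation}{section}

\title[Edge Limits of Random Matrix Products]{Edge Limits of Random Matrix Products: Classification and the Limiting Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

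\begin{document}

\begin{abstract}
We study the largest singular values of a product of independent invariant random matrices when the size and the number of factors both tend to infinity. For identically distributed real, complex or quaternion factors we give necessary and sufficient conditions for convergence to a limit of infinite rank, with no moment or support assumptions. The possible limits are classified by a L\'evy--Khintchine formula. The known process interpolating between Airy and picket fence statistics is the Gaussian member of this family, and the family also contains jump processes. The criterion holds for every $\beta>0$ whenever the $\beta$-product process exists. For $\beta=1,2,4$ we also construct the joint limit of the products over all time windows. It is a family of operators on $\ell^2$ driven by a L\'evy process on the group of infinite triangular matrices.
\end{abstract}

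\maketitle

\section{Introduction}

Take $\F$ to be the reals, complex numbers or quaternions, of real dimension $\beta$. Let $X_1,X_2,\ldots$ be independent invertible $N\times N$ random matrices over $\F$ which are \emph{right invariant}, meaning that multiplication on the right by a unitary matrix preserves their laws. The squared singular values $\by^{(T)}$ of $X_T\cdots X_1$ form a Markov chain on
\[ \cR^N:=\{\bx\in\R^N: x_1\ge\cdots\ge x_N>0\}. \]
Its law depends on $X_\tau$ only through the squared singular values $\bx^{(\tau)}$ of $X_\tau$.

Gorin and Marcus \cite{GM} used Jack polynomials to extend the transition rule to all $\beta>0$. We use the following form of their definition. Put $\theta=\beta/2$. The \emph{corners} of $\bx\in\R^N$ are the random vectors $\bx^{[N]}=\bx,\bx^{[N-1]},\ldots,\bx^{[1]}$, where $\bx^{[n-1]}$ lists the roots of
\begin{equation}\label{eq:corner}
\sum_{i=1}^n w_i\prod_{j\ne i}\bigl(z-x^{[n]}_j\bigr)
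\end{equation}
and a new Dirichlet$(\theta,\ldots,\theta)$ vector $w$ is drawn at each step. Write $\det$ for the product of the coordinates of a vector. For $\bx\in\cR^N$ define the random vector $\ell(\bx)$ by
\[ \ell_1(\bx)+\cdots+\ell_n(\bx)=\log\det\bx^{[n]},\qquad 1\le n\le N. \]

\begin{definition}
A random $\bx\in\cR^N$ is \emph{admissible} if for each $\ba\in\cR^N$ there is a random $\ba\boxtimes_\beta\bx\in\cR^N$ such that $\ell(\ba\boxtimes_\beta\bx)$ is distributed as the independent sum $\ell(\ba)+\ell(\bx)$. The \emph{$\beta$-product process} of independent admissible factors $\bx^{(1)},\bx^{(2)},\ldots$ is the Markov chain with $\by^{(0)}=1^N$ and $\by^{(T)}=\by^{(T-1)}\boxtimes_\beta\bx^{(T)}$.
\end{definition}

For $\beta=1,2,4$ every $\bx$ is admissible and we recover the chain above. Ahn \cite{Ahn} proved that $\beta$-Jacobi ensembles are admissible for all $\beta>0$. It is conjectured that every $\bx$ is admissible for all $\beta>0$.

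When $T$ is proportional to $N$, the largest particles have a critical behavior. For complex Ginibre factors this was found by Akemann--Burda--Kieburg \cite{ABK} and Liu--Wang--Wang \cite{LWW}. Ahn \cite{Ahn} obtained the limit as a process in time, the \emph{interpolating process}, for complex Ginibre and Jacobi factors. He later gave sufficient conditions for the same limit with more general complex invariant factors \cite{Ahn2}. For Jacobi factors and general $\beta$ he proved convergence of moments and conjectured convergence in law, the moment problem being indeterminate.

This article answers two questions. Which processes can appear at the edge, and exactly when does each appear? What is the limit of the whole family of products $X_b\cdots X_{a+1}$, with both ends free? We treat them in Sections \ref{ss:class} and \ref{ss:flow}, and describe the method in Section \ref{ss:method}.

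\subsection{Classification of Edge Limits}\label{ss:class}

Limits will take values in
\[ \Omega:=\Bigl\{\omega=(\omega_1,\omega_2,\ldots;m):\ \omega_1\ge\omega_2\ge\cdots\ge0,\ \ \gamma:=m-\sum_i\omega_i\ge0\Bigr\}, \]
with the topology of coordinatewise convergence. The sets $\{m\le C\}$ are compact. For a nonnegative ordered $N$-vector $\bx$ put
\[ m(\bx):=\frac1N\sum_ix_i,\qquad \iota(\bx):=\Bigl(\frac{x_1}N,\ldots,\frac{x_N}N,0,\ldots;m(\bx)\Bigr)\in\Omega. \]
This is the edge scaling of \cite{LWW,Ahn}, once constants are absorbed into the factors. The identity matrix converges to $\fe:=(0,0,\ldots;1)$. Let $\Omega^\circ$ be the set of points of \emph{infinite rank}, that is, those with $\gamma>0$ or with all $\omega_i>0$. We measure the distance from a scalar matrix by
\[ v(\bx):=\frac1{N^2}\sum_i\Bigl(\frac{x_i}{m(\bx)}-1\Bigr)^2,\qquad v(\omega):=\frac1{m^2}\sum_i\omega_i^2. \]
Both lie in $[0,1]$, and $v(\bx)=v(\iota(\bx))-1/N$.

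\begin{theorem}[Convergence Criterion]\label{thm:crit}
Let $\beta>0$ and let $T_N\to\infty$ be integers. For each $N$ let the factors be independent copies of an admissible $\bx=\bx(N)$. Then $\iota(\by^{(T_N)})$ converges in distribution to a random element of $\Omega^\circ$ if and only if both of the following hold.
\begin{enumerate}
\item[(A)] The sum $\sum_{\tau\le T_N}\log m(\bx^{(\tau)})$ converges in distribution.
\item[(B)] The measures $\Lambda_N:=T_N\,\E[\,v(\bx);\,\iota(\bx)\in\cdot\,]$ converge weakly on $\Omega$ to a finite measure $\Lambda$ carried by $\Omega^\circ$.
\end{enumerate}
In that case $\iota(\by^{(\lfloor tT_N\rfloor)})$ converges in finite dimensional distributions to a Markov process $(\omega(t))_{t\ge0}$ on $\Omega^\circ$ started at $\fe$.
\end{theorem}

We will see that $\ell$ extends to $\Omega^\circ$. For $\xi\in\R^n$ and $z\in\mathbb{C}^n$, $n\ge1$, set
\[ \phi_\xi(\omega):=\E e^{\bi\langle\xi,\ell(\omega)\rangle},\qquad \bar\xi:=\sum_j\xi_j,\qquad q(z):=\sum_jz_j\Bigl(\frac{z_j-1}{\beta}-j+1\Bigr). \]
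The integrals of the functions $\phi_\xi$ determine a probability measure on $\Omega^\circ$, by Theorem \ref{thm:cont}.

\begin{theorem}[L\'evy--Khintchine Formula]\label{thm:lk}
The transition probabilities of any limit in Theorem \ref{thm:crit} are determined by
\begin{equation}\label{eq:trans}
\E[\phi_\xi(\omega(t))\mid\omega(s)]=\phi_\xi(\omega(s))\,e^{(t-s)\psi(\xi)},
\end{equation}
where
\begin{equation}\label{eq:lk}
\psi(\xi)=a\,q(\bi\xi)-\frac b2\bar\xi^2+\bi c\bar\xi+\int\bigl(\phi_\xi(\omega)-1-\bi\bar\xi\sin\log m\bigr)\,\Pi(d\omega).
\end{equation}
Here $a,b\ge0$, $c\in\R$, and $\Pi$ is a measure on $\Omega^\circ\setminus\{\fe\}$ which integrates $\min(1,v+\log^2m)$. Moreover $\Lambda=a\delta_\fe+v\Pi$.

Conversely, for $\beta=1,2,4$ every function of the form \eqref{eq:lk} arises from a limit. For every $\beta>0$ this holds whenever $\Pi$ is carried by $\{\omega_2=0\}$.
\end{theorem}

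\begin{example}
Let $\beta\in\{1,2,4\}$ and $X=DU$, with $U$ Haar distributed and $D$ an independent diagonal matrix. Suppose the entries of $D^2$ are i.i.d., positive, of mean one, with tail asymptotic to $y^{-\alpha}$ for some $1<\alpha<2$. Take $T_N=\lfloor N^{\alpha-1}\rfloor$. Condition (A) follows from the stable limit theorem, since $m<1/2$ has exponentially small probability. Factors with all $x_i\le\e N$ contribute $O(\e^{2-\alpha})$ to $\Lambda_N$, and the others typically have one large entry. So (B) holds, $a=0$, and $\Pi$ is the image of $\alpha y^{-\alpha-1}dy$ under $y\mapsto(y,0,\ldots;1+y)$. This gives a one-parameter family of edge limits, reached with far fewer than $N$ factors.
\end{example}

We call the limit with $\psi(\xi)=q(\bi\xi)$ the \emph{Brownian limit}. It does not require identically distributed factors.

\begin{theorem}[Brownian Limit]\label{thm:bm}
Let $\beta>0$ and let the factors be independent and admissible. Suppose that for each $t>0$, in probability,
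\[ \max_{\tau\le tT_N}v(\bx^{(\tau)})\to0,\qquad \sum_{\tau\le tT_N}v(\bx^{(\tau)})\to t,\qquad \prod_{\tau\le tT_N}m(\bx^{(\tau)})\to1. \]
Then $\iota(\by^{(\lfloor tT_N\rfloor)})$ converges in finite dimensional distributions to the Brownian limit. For each $t>0$ this limit almost surely has $\gamma=0$ and $\omega_i(t)>0$ for all $i$.
\end{theorem}

The same proof applies to the Jacobi factors of \cite[Section 1.2]{Ahn}; see Section \ref{ss:jacobi}. It gives the convergence conjectured there, and shows that for $\beta=2$ the Brownian limit is the exponential of the interpolating process.

\subsection{The Limiting Flow}\label{ss:flow}

Now let $\beta\in\{1,2,4\}$. Put $Q_0=I$ and factor $X_\tau Q_{\tau-1}=Q_\tau R_\tau$, with $Q_\tau$ unitary and $R_\tau$ upper triangular with positive diagonal. For $s<t$ let $R^N_{s,t}$ be the product of the $R_\tau$ with $sT_N<\tau\le tT_N$, later factors on the left, and let $Y^N_{s,t}$ be the same product of the $X_\tau$. Then
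\[ M^N_{s,t}:=\frac1NR^N_{s,t}(R^N_{s,t})^*=Q_{\lfloor tT_N\rfloor}^*\Bigl(\frac1NY^N_{s,t}(Y^N_{s,t})^*\Bigr)Q_{\lfloor tT_N\rfloor}. \]
These matrices record the singular values of all the products. They also record the angles between left singular vectors of products with a common final time. We regard finite matrices as operators on $\ell^2$ by adding zeros, and write $A^{[n]}$ for the upper left $n\times n$ block of a matrix $A$.

\begin{theorem}[Joint Limit]\label{thm:flow}
Assume (A) and (B) for identically distributed factors, or the hypotheses of Theorem \ref{thm:bm}. There is a family $(R_{s,t})_{0\le s<t}$ of infinite upper triangular random matrices, with stationary independent increments and $R_{r,t}=R_{s,t}R_{r,s}$, whose law depends only on $\beta$ and $\psi$, such that the following hold.
\begin{enumerate}
\item The limit $M_{s,t}:=\lim_{n\to\infty}\frac1nR^{[n]}_{s,t}(R^{[n]}_{s,t})^*$ exists in probability, in Hilbert--Schmidt norm.
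\item The family $(R^N_{s,t},M^N_{s,t})$ converges in finite dimensional distributions to $(R_{s,t},M_{s,t})$, entrywise in the first component and in Hilbert--Schmidt norm in the second.
\end{enumerate}
In particular the squared singular values of the matrices $N^{-1/2}Y^N_{s,t}$ converge jointly to the eigenvalues of the operators $M_{s,t}$.
\end{theorem}

\begin{theorem}[Brownian Flow]\label{thm:bflow}
For the Brownian limit the following hold.
\begin{enumerate}
\item $R_{s,t}$ solves the It\^o equation $d_tR_{s,t}=dZ(t)\,R_{s,t}$, $R_{s,s}=I$. Here $Z$ is upper triangular with independent entries, $Z_{ij}$ for $i<j$ is a Brownian motion in $\F$ with $\E|Z_{ij}(t)|^2=t$, and
\[ Z_{jj}(t)=\frac{B_j(t)}{\sqrt{2\beta}}-\Bigl(\frac{j-1}2+\frac1{4\beta}\Bigr)t \]
for standard real Brownian motions $B_j$.
\item $M_{s,t}$ is trace class, and for $r<s<t$ we have, in probability and in trace norm,
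\[ M_{r,t}=R_{s,t}M_{r,s}R_{s,t}^*:=\lim_{n\to\infty}R_{s,t}M_{r,s}^{[n]}R_{s,t}^*. \]
\item Let $t_0<\cdots<t_k$. The spectra of the $M_{t_i,t_j}$, $i<j$, are jointly distributed as the squared singular values of
\[ D_jG_jD_{j-1}\cdots G_{i+2}D_{i+1}. \]
All these matrices are independent, $D_l^2$ is diagonal with entries distributed as $(\omega_p(t_l-t_{l-1}))_{p\ge1}$, and $G_l$ is an infinite Ginibre matrix over $\F$ with $\E|(G_l)_{11}|^2=1$.
\end{enumerate}
\end{theorem}

Thus $M$ stands to the interpolating process roughly as the directed landscape \cite{DOV} stands to the Airy line ensemble.

We do not prove the admissibility conjecture, nor the prediction in \cite{Ahn} that the Brownian limit has $\beta$-Airy statistics as $t\to0$. Limits of finite rank are excluded throughout.

\subsection{Method}\label{ss:method}

The vector $\ell(\by^{(T)})$ is distributed as an ordinary random walk. For $\beta=1,2,4$ this is the basis of Newman's computation of Lyapunov exponents \cite{New}, and Hanin--Nica \cite{HN} studied the first coordinate for $T$ proportional to $N$. Our main tool, Theorem \ref{thm:cont}, says that the edge of a random spectrum converges exactly when the coordinates of $\ell$ converge. It uses bounded test functions, so no moment problem for the limit arises. A uniform expansion of $\phi_\xi$ near scalar matrices then brings the problem within the classical theory of sums.

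The space $\Omega$ and the behavior of corners near it are due to Pickrell \cite{Pic} and Olshanski--Vershik \cite{OV} for $\beta=2$, and to Assiotis--Najnudel \cite{AN} for all $\beta$. Building infinite dimensional dynamics from consistent finite ones is the method of intertwiners of Borodin--Olshanski \cite{BO}, applied to interacting diffusions in \cite{AM}. In fixed dimension the analogue of \eqref{eq:lk} is Gangolli's formula \cite{Gan}. For Gaussian factors, finite blocks of $R_{s,t}$ and their Gram matrices appear in work on deep linear networks \cite{LNR,BLR}.

Section \ref{sec:pre} collects known facts, and Section \ref{sec:prod} discusses admissibility. Section \ref{sec:obs} contains the continuity theorem and the expansion. We prove Theorems \ref{thm:crit}, \ref{thm:lk} and \ref{thm:bm} in Section \ref{sec:edge}, and Theorems \ref{thm:flow} and \ref{thm:bflow} in Section \ref{sec:flow}.

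\section{Preliminaries}\label{sec:pre}

\subsection{Jack Symmetric Functions}

Let $p_k$ be the power sums and $J_\kappa$ the integral form Jack functions with parameter $1/\theta$. We use the following facts from \cite[Chapter VI, Section 10]{Mac}. In the power sum basis,
\begin{equation}\label{eq:jack}
J_\kappa=p_1^{|\kappa|}+q(\kappa)\,p_1^{|\kappa|-2}p_2+\cdots,\qquad J_\kappa(1^N)=\prod_{(i,j)\in\kappa}\Bigl(N-i+1+\frac{j-1}\theta\Bigr).
\end{equation}
The coefficients of $J_{(k)}$ in this basis are nonnegative, and $J_{(1^n)}$ is a positive multiple of the elementary symmetric function $e_n$. In $N$ variables put $\wh J_\kappa=J_\kappa/J_\kappa(1^N)$. Then $\wh J_{\kappa+1^N}=\det\cdot\wh J_\kappa$.

The roots of \eqref{eq:corner} are the eigenvalues of $\mathrm{diag}(\bx^{[n]})$ compressed to the hyperplane orthogonal to $(\sqrt{w_i})_i$. So they interlace $\bx^{[n]}$, depend continuously and monotonically on it, and commute with increasing affine maps of the line.

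\begin{proposition}[\cite{OO}]\label{prop:oo}
If $\bx\in\R^N$ and $\kappa$ has at most $n\le N$ parts, then $\E\wh J_\kappa(\bx^{[n]})=\wh J_\kappa(\bx)$.
\end{proposition}

Removing the full columns of $\kappa$ before each step gives
\begin{equation}\label{eq:ell}
\wh J_\kappa(\bx)=\E e^{\langle\kappa,\ell(\bx)\rangle},\qquad \bx\in\cR^N.
\end{equation}

\subsection{Heckman--Opdam Hypergeometric Functions}

Fix $n$ and let $\rho=\theta(\frac{n-1}2,\frac{n-3}2,\ldots,\frac{1-n}2)$. Let $F_z$ be the Heckman--Opdam function of type $A_{n-1}$ with multiplicity $\theta$, extended from trace zero vectors to $\R^n$ by an exponential factor and normalized by $F_z(0)=1$. It is symmetric in $z$. The integral representation over interlacing arrays \cite{BG,Sun} extends \eqref{eq:ell} to
\[ F_{z+\rho}(\log\bx)=\E e^{\langle z,\ell(\bx)\rangle},\qquad \bx\in\cR^n,\ z\in\mathbb{C}^n. \]
Since $F_{-\rho}=F_\rho=1$, we have
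\begin{equation}\label{eq:rho}
\E e^{-2\langle\rho,\ell(\bx)\rangle}=1.
\end{equation}

\begin{lemma}\label{lem:inv}
For each symmetric $f\in C_c^\infty((0,\infty)^n)$ there is a smooth $g$ on $\R^n$ with $|g(l)|\le Ce^{-\langle\rho,l\rangle}$ and $f(\bx)=\E g(\ell(\bx))$ for all $\bx\in\cR^n$. Consequently the law of a random $\bx\in\cR^n$ is determined by the law of $\ell(\bx)$.
\end{lemma}

\begin{proof}
By Opdam's Paley--Wiener and inversion theorems \cite{Opd}, $f(\bx)=\int F_{\bi y}(\log\bx)\,\nu(dy)$ for a complex measure $\nu$ on $\R^n$ with all absolute moments finite. Take $g(l)=e^{-\langle\rho,l\rangle}\int e^{\bi\langle y,l\rangle}\nu(dy)$. By \eqref{eq:rho}, Fubini's theorem applies, also when $\bx$ is random.
\end{proof}

\subsection{Sums of Independent Vectors}

The following is classical; see \cite[Chapter 15]{Kal}.

\begin{lemma}\label{lem:sums}
Let $\eta_N$ be random vectors in $\R^n$ and $T_N\to\infty$. The sum of $T_N$ independent copies of $\eta_N$ converges in distribution if and only if $T_N(\E e^{\bi\langle\xi,\eta_N\rangle}-1)$ converges pointwise to a continuous function. In that case:
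\begin{enumerate}
\item the convergence is locally uniform;
\item $T_N\E g(\eta_N)$ converges for every bounded smooth $g$ with $g(0)=0$, and if $g$ vanishes near $0$ the limit is the integral of $g$ against the L\'evy measure;
\item $\sup_NT_N\P(|\eta_N|>L)\to0$ as $L\to\infty$.
\end{enumerate}
\end{lemma}

\section{$\beta$-Product Processes}\label{sec:prod}

By Lemma \ref{lem:inv}, the law of $\ba\boxtimes_\beta\bx$ is unique and depends measurably on $\ba$ and on the law of $\bx$. So product processes are well defined, and mixtures of admissible laws are admissible. For bounded random vectors, the variables $\det\bx^{[n]}$ are determined by their joint moments. By \eqref{eq:ell}, our definition is then equivalent to the relation
\begin{equation}\label{eq:gm}
\E\wh J_\kappa(\ba\boxtimes_\beta\bx)=\wh J_\kappa(\ba)\,\E\wh J_\kappa(\bx)
\end{equation}
used in \cite{GM,Ahn}.

\begin{proposition}\label{prop:adm}
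For $\beta=1,2,4$ every $\bx$ is admissible, and $\boxtimes_\beta$ is given by matrix multiplication. For every $\beta>0$, a vector with $N-1$ equal coordinates is admissible.
\end{proposition}

\begin{proof}
Let $\beta\in\{1,2,4\}$ and let $A=QR$ be right invariant with squared singular values $\ba$. The spectra of the blocks $(A^*A)^{[n]}=(R^{[n]})^*R^{[n]}$ are distributed as the corners of $\ba$ \cite{Ner}. So $\ell(\ba)$ is distributed as $(\log R_{jj}^2)_j$. If $X$ is right invariant and independent of $A$, then $XQ=Q'R'$ is distributed as $X$ and is independent of $A$. The triangular factor of $XA$ is $R'R$, and diagonals of triangular matrices multiply. This proves the first claim.

Now let $\beta>0$. By \cite[Theorem 1.1]{Ahn} with $M=1$ and by scaling, $(1,\ldots,1,u)$ is admissible when $u$ is a Beta variable, and the product is bounded by $a_1$. The coordinates of $\ell$ add up to $\log\det$. Conditioning on this sum shows that $(1,\ldots,1,u)$ is admissible for almost every fixed $u\in(0,1)$. By compactness in \eqref{eq:gm}, this holds for every $u\in(0,1]$. For $u>1$ we invert all three vectors. This preserves \eqref{eq:gm}, because the determinants are now deterministic and $\wh J_\kappa(\bx^{-1})=(\det\bx)^{-\kappa_1}\wh J_{\kappa^*}(\bx)$ with $\kappa^*_j=\kappa_1-\kappa_{N+1-j}$. Scalar multiples of admissible vectors are admissible.
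\end{proof}

\section{Observables}\label{sec:obs}

\subsection{Corners of Points of $\Omega$}

We evaluate symmetric functions on $\Omega$ by $p_1(\omega)=m$ and $p_k(\omega)=\sum_i\omega_i^k$ for $k\ge2$. These functions are continuous and separate points. Hence $\omega_N\to\omega$ if and only if $p_k(\omega_N)\to p_k(\omega)$ for every $k$. The next lemma is essentially contained in \cite{OV,AN}. We include a short proof.

\begin{lemma}\label{lem:bdry}
For each $\omega\in\Omega$ there is a random array $(\omega^{[n]})_{n\ge1}$, with consecutive rows related by \eqref{eq:corner} and with $\E\wh J_\kappa(\omega^{[n]})=J_\kappa(\omega)$ for $\kappa$ with at most $n$ parts, such that:
\begin{enumerate}
\item if $N\to\infty$ and $\iota(\bx_N)\to\omega$, then $(\bx_N^{[1]},\ldots,\bx_N^{[n]})$ converges to $(\omega^{[1]},\ldots,\omega^{[n]})$ in distribution and in moments;
\item $\iota(\omega^{[n]})\to\omega$ in probability as $n\to\infty$;
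\item all entries are at least $\gamma$. If $\gamma=\omega_n=0$ then $\det\omega^{[n]}=0$ almost surely, and otherwise $\det\omega^{[n]}>0$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\iota(\bx_N)\to\omega$. One such sequence is $\bx_N=(N\omega_i+\gamma)_{i\le N}$. Proposition \ref{prop:oo} and \eqref{eq:jack} give $\E\wh J_\kappa(\bx_N^{[n]})\to J_\kappa(\omega)$. Since $m(\bx^{[n]})=\E[\bx^{[1]}\mid\bx^{[n]}]$, Jensen's inequality gives
\begin{equation}\label{eq:mom}
\E\,m(\bx^{[n]})^k\le\E(\bx^{[1]})^k=\wh J_{(k)}(\bx)\le m(\bx)^k\prod_{j=0}^{k-1}(1+j/\theta).
\end{equation}
So the limiting moments determine a law on ordered nonnegative $n$-vectors, and $\bx_N^{[n]}$ converges to it. The step \eqref{eq:corner} is continuous, so the lower rows converge jointly. This defines the array and proves (1).

By \eqref{eq:jack}, $\E J_\kappa(\iota(\omega^{[n]}))=n^{-|\kappa|}J_\kappa(1^n)J_\kappa(\omega)\to J_\kappa(\omega)$. By linearity the same convergence holds for the symmetric function $(p_k-p_k(\omega))^2$. This proves (2).

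Interlacing applied to the particular sequence above shows that all entries are at least $\gamma$. If $\gamma=\omega_n=0$, then $\E\det\omega^{[n]}=J_{(1^n)}(\omega)=0$. If $\omega_n>0$, monotonicity and scaling reduce the claim to $\omega=(1^n,0,\ldots;n)$. Then $\E\wh J_\kappa(\omega^{[n]})=J_\kappa(1^n)$. By the Laguerre case of Kadell's integral \cite{Kad}, these are the moments of the density proportional to $\prod_{i<j}|y_i-y_j|^{\beta}\prod_iy_i^{\theta-1}e^{-\theta y_i}$ on $(0,\infty)^n$. This proves (3).
\end{proof}

By (3), we can define $\ell(\omega)$ for $\omega\in\Omega^\circ$ by the same formula as $\ell(\bx)$. From $\E\bx^{[1]}=m(\bx)$ and \eqref{eq:mom} with $k=2$, the inequalities of Paley--Zygmund and Markov give constants $c_0,C_0>0$, depending only on $\beta$, with
\begin{equation}\label{eq:pz}
\P\bigl(|\ell_1(\bx)-\log m(\bx)|\le C_0\bigr)\ge c_0\qquad\text{for every fixed }\bx\in\cR^N.
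\end{equation}

\begin{theorem}[Continuity Theorem]\label{thm:cont}
Let $\bz_N$ be arbitrary random elements of $\cR^N$. Then $\iota(\bz_N)$ converges in distribution to a random $\omega\in\Omega^\circ$ if and only if $(\ell_1(\bz_N),\ldots,\ell_n(\bz_N))$ converges in distribution in $\R^n$ for every $n$. The limit of $\ell(\bz_N)$ is then $\ell(\omega)$. The law of any random $\omega\in\Omega^\circ$ is determined by the law of $\ell(\omega)$.
\end{theorem}

\begin{proof}
The law of $\ell(\omega)$ determines that of each $\omega^{[n]}$ by Lemma \ref{lem:inv}, and so determines that of $\omega$ by Lemma \ref{lem:bdry}(2). The forward implication follows from Lemma \ref{lem:bdry}(1) and (3).

Conversely, suppose $\ell(\bz_N)$ converges. By \eqref{eq:pz}, $m(\bz_N)$ is tight, so $\iota(\bz_N)$ is tight in $\Omega$. Let $\omega$ be a subsequential limit. Then $\det\omega^{[n]}$ is the limit in law of $\exp(\ell_1+\cdots+\ell_n)$, so it is almost surely positive for each $n$. By Lemma \ref{lem:bdry}(3), $\omega\in\Omega^\circ$ almost surely. The law of $\ell(\omega)$ does not depend on the subsequence, and so neither does the law of $\omega$.
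\end{proof}

\subsection{Expansion near Scalar Matrices}

For fixed $\bx\in\cR^N$ and $\xi\in\R^n$ with $N\ge\max(n,2)$, define $\phi_\xi(\bx)$ and $K_\xi(\bx)$ by
\begin{equation}\label{eq:K}
\phi_\xi(\bx):=\E e^{\bi\langle\xi,\ell(\bx)\rangle}=m(\bx)^{\bi\bar\xi}\bigl(1+v(\bx)K_\xi(\bx)\bigr),
\end{equation}
with $K_\xi=q(\bi\xi)$ when $v=0$. Define $K_\xi(\omega)$ for $\omega\in\Omega^\circ$ in the same way.

\begin{lemma}\label{lem:exp}
Uniformly in $N$, in $\bx\in\cR^N$, and in $\xi$ in a compact subset of $\R^n$,
\begin{align}
|K_\xi(\bx)-q(\bi\xi)|&\le C\bigl(v(\bx)^{1/2}+N^{-1}\bigr),\label{eq:exp}\\
\E\bigl|\bx^{[n]}/m(\bx)-1^n\bigr|^{2p}&\le C_{n,p}\,v(\bx)^p,\qquad p=1,2,\ldots.\label{eq:conc}
\end{align}
The same bounds hold on $\Omega^\circ$ with $N=\infty$. If $\iota(\bx_N)\to\omega\in\Omega^\circ$, then $K_\xi(\bx_N)\to K_\xi(\omega)$. Finally, uniformly in $n\ge2$ and $\omega\in\Omega^\circ$,
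\begin{equation}\label{eq:dom}
\P\bigl(v(\omega^{[n]})>\e\bigr)\le C_\e\,v(\omega).
\end{equation}
\end{lemma}

\begin{proof}
By scaling assume $m(\bx)=1$. Put $\bu=\bx-1^N$ and $v=v(\bx)$. Then $p_1(\bu)=0$, $p_2(\bu/N)=v$, and $|p_k(\bu/N)|\le v^{k/2}$. By Proposition \ref{prop:oo} and \eqref{eq:jack}, for $\mu$ with at most $n$ parts,
\begin{equation}\label{eq:u}
\E\wh J_\mu(\bx^{[n]}-1^n)=\wh J_\mu(\bu)=
\begin{cases}0&|\mu|=1,\\ q(\mu)v+O(v/N)&|\mu|=2,\\ O(v^{|\mu|/2})&|\mu|\ge3.\end{cases}
\end{equation}
Expanding $p_2^p$ in Jack polynomials of degree $2p$ gives \eqref{eq:conc}.

Next expand the $n$-variable polynomial $\wh J_\kappa(1^n+\cdot)$ in the $\wh J_\mu$. By \eqref{eq:u} and Proposition \ref{prop:oo},
\begin{equation}\label{eq:kap}
\wh J_\kappa(\bx)=1+c_\kappa v+O(v/N+v^{3/2})
\end{equation}
for a constant $c_\kappa$. Let $\iota(\bx)\to(\e,0,\ldots;1)$. Then $v\to\e^2$, and by \eqref{eq:jack} the left side tends to $1+q(\kappa)\e^2+O(\e^3)$. Hence $c_\kappa=q(\kappa)$.

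Put $d_j=\det\bx^{[j]}$ for $j\le n$. Then $e^{\langle z,\ell\rangle}=\prod_jd_j^{z_j-z_{j+1}}$, where $z_{n+1}=0$. Let $P_z(d)$ be the second order Taylor polynomial of this function at $d=1^n$. The quantity
\[ \E P_z(d)-1-vq(z) \]
is a polynomial in $z$ of degree at most two. If $z=\kappa$ is a partition with $\kappa_1\le2$, then $P_z$ equals the function itself, so by \eqref{eq:ell} and \eqref{eq:kap} the quantity is $O(v/N+v^{3/2})$. In the variables $z_j-z_{j+1}$ these partitions are the nonnegative integer points with sum at most two, and values at these points determine a quadratic polynomial. So the same bound holds locally uniformly in $z$.

For $z=\bi\xi$ the function has modulus one. It therefore differs from $P_z(d)$ by at most $C|d-1^n|^3$ on all of $(0,\infty)^n$. Interlacing gives $|d_j-1|\le(1+|\bx^{[n]}-1^n|)^n-1$, so $\E|d-1^n|^3\le Cv^{3/2}$ by \eqref{eq:conc}. This proves \eqref{eq:exp}.

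If $\iota(\bx_N)\to\omega\in\Omega^\circ$, then $m$, $v$ and $\phi_\xi$ converge. So $K_\xi$ converges, by \eqref{eq:K} if $v(\omega)>0$ and by \eqref{eq:exp} if $v(\omega)=0$. The bounds pass to the limit.

For \eqref{eq:dom} assume $m=1$ and put $\bu'=(\omega^{[n]}-1^n)/n$. The limit of \eqref{eq:u} for $|\mu|=2$ gives $\E[p_1(\bu')^2+p_2(\bu')]\le Cv(\omega)$, with $C$ independent of $n$. Since $v(\omega^{[n]})\le p_2(\bu')/(1+p_1(\bu'))^2$, Markov's inequality finishes the proof.
\end{proof}

\section{Local Fluctuations at the Edge}\label{sec:edge}

We first pass from the random walk to the Markov process.

\begin{lemma}\label{lem:markov}
Let the factors be independent and admissible. Suppose that for all $s<t$ and all $n$, the first $n$ coordinates of the independent sum $\sum_{sT_N<\tau\le tT_N}\ell(\bx^{(\tau)})$ converge to a law with characteristic function $\chi_{s,t}$. Then $\iota(\by^{(\lfloor tT_N\rfloor)})$ converges in finite dimensional distributions to the Markov process on $\Omega^\circ$, started at $\fe$, with
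\[ \E[\phi_\xi(\omega(t))\mid\omega(s)]=\phi_\xi(\omega(s))\chi_{s,t}(\xi). \]
\end{lemma}

\begin{proof}
Start the chain at time $\lfloor sT_N\rfloor$ from points $\ba_N$ with $\iota(\ba_N)\to\omega\in\Omega^\circ$. At time $\lfloor tT_N\rfloor$ its vector $\ell$ is distributed as $\ell(\ba_N)$ plus the sum above, and so converges. By Theorem \ref{thm:cont}, the state converges to a law on $\Omega^\circ$ which depends only on $\omega,s,t$ and satisfies the stated identity. The transition kernels thus converge along every sequence of starting points converging in $\Omega^\circ$. The claim follows by induction on the number of times, using the extended continuous mapping theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

By \eqref{eq:K},
\begin{equation}\label{eq:split}
T_N\bigl(\E\phi_\xi(\bx)-1\bigr)=T_N\bigl(\E\,m(\bx)^{\bi\bar\xi}-1\bigr)+T_N\E\bigl[v(\bx)\,m(\bx)^{\bi\bar\xi}K_\xi(\bx)\bigr].
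\end{equation}

Assume (A) and (B). The first term on the right tends to $\psi_0(\bar\xi)$, where $e^{\psi_0}$ is the characteristic function of the limit in (A). By Lemma \ref{lem:exp}, $K_\xi$ is bounded and converges along sequences converging in $\Omega^\circ$. So \eqref{eq:split} tends to
\begin{equation}\label{eq:psi}
\psi(\xi):=\psi_0(\bar\xi)+\int m^{\bi\bar\xi}K_\xi\,d\Lambda,
\end{equation}
which is continuous by dominated convergence. Lemmas \ref{lem:sums} and \ref{lem:markov} give convergence to the Markov process \eqref{eq:trans}.

Conversely, assume that $\iota(\by^{(T_N)})$ converges to a random element of $\Omega^\circ$. By Theorem \ref{thm:cont}, Lemma \ref{lem:sums} applies to $\eta_N=(\ell_1(\bx),\ldots,\ell_n(\bx))$ for every $n$. Call the limit of \eqref{eq:split} $\psi(\xi)$.

\smallskip
\textbf{Step 1: the masses of $\Lambda_N$ are bounded.} For fixed $\bz\in\cR^N$ put
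\[ h(\bz):=\int_0^1\bigl(1-\Re\,\phi_{(\sigma,-\sigma)}(\bz)\bigr)d\sigma=\E\Bigl[1-\frac{\sin(\ell_1-\ell_2)}{\ell_1-\ell_2}\Bigr]. \]
We claim that $h\ge cv$ for some $c>0$ and all large $N$. Otherwise there are $\bz_N$ along a subsequence with $m(\bz_N)=1$, $h(\bz_N)/v(\bz_N)\to0$ and $\iota(\bz_N)\to\omega$. Since $\Re\,q(\bi\sigma,-\bi\sigma)=-\sigma^2/\theta$, the bound \eqref{eq:exp} rules out $v(\omega)=0$. But $h(\bz_N)\to0$ forces $\ell_1-\ell_2\to0$ in probability, so $\det\omega^{[2]}=(\omega^{[1]})^2$ almost surely. Taking expectations gives $J_{(1,1)}(\omega)=J_{(2)}(\omega)$, that is, $v(\omega)=0$. This contradiction proves the claim. Now $\Lambda_N(\Omega)\le c^{-1}T_N\E h(\bx)$, which is bounded by Lemma \ref{lem:sums}(1).

\smallskip
\textbf{Step 2: subsequential limits.} By \eqref{eq:pz} and Lemma \ref{lem:sums}(3), $\sup_NT_N\P(m(\bx)>L)\to0$ as $L\to\infty$. Since $v\le1$, the $\Lambda_N$ are tight. Let $\Lambda$ be a subsequential limit. For every $n$ and $\e>0$, Lemma \ref{lem:bdry}(1) and (3) give, along the subsequence,
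\[ \Lambda\{\gamma=\omega_n=0\}\le\liminf T_N\P(\det\bx^{[n]}<\e). \]
The right side tends to zero with $\e$ by Lemma \ref{lem:sums}(3). So $\Lambda$ is carried by $\Omega^\circ$, and (B) holds along the subsequence. Then \eqref{eq:split} with $n=1$ and Lemma \ref{lem:sums} show that (A) and \eqref{eq:psi} hold along it too. It remains to prove that $\Lambda$ does not depend on the subsequence, since the same argument then gives (A) along the full sequence.

\smallskip
\textbf{Step 3: uniqueness on $\{v>0\}$.} Let $\Pi':=v^{-1}\Lambda$ on $\{v>0\}$. Let $f\in C_c^\infty((0,\infty)^n)$ be symmetric and vanish near the multiples of $1^n$. Take $g$ from Lemma \ref{lem:inv}. Then $g(0)=f(1^n)=0$ and $T_N\E f(\bx^{[n]})=T_N\E g(\eta_N)$.

We show that this converges along the full sequence. Let $0\le\zeta\le1$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $L\ge2$, $T_N\E[g(\eta_N)\zeta(\eta_N/L)]$ converges by Lemma \ref{lem:sums}(2). By Cauchy--Schwarz, the square of the remainder is at most
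\[ C\,T_N\E\bigl[e^{-2\langle\rho,\eta_N\rangle}(1-\zeta(\eta_N))\bigr]\cdot T_N\P(|\eta_N|>L). \]
By \eqref{eq:rho}, the first factor is $C\,T_N\E[1-e^{-2\langle\rho,\eta_N\rangle}\zeta(\eta_N)]$, which converges by Lemma \ref{lem:sums}(2). The second is uniformly small for large $L$. So the limit exists.

By \eqref{eq:conc} with $p=2$, $|\E[f(\bx^{[n]})\mid\bx]|\le Cv(\bx)^2$. Thus $\E[f(\bx^{[n]})\mid\bx]/v(\bx)$ is bounded, and converges along sequences converging in $\Omega^\circ$, to zero if $v(\omega)=0$. Computing along the subsequence, we get
\[ \lim_{N\to\infty}T_N\E f(\bx^{[n]})=\int\E f(\omega^{[n]})\,\Pi'(d\omega). \]
So the measure $\int\P(\omega^{[n]}\in\cdot)\,\Pi'(d\omega)$, restricted to vectors which are not multiples of $1^n$, does not depend on the subsequence.

Now let $H$ be continuous on $\Omega$ with compact support in $\{m>0,\,v>0\}$. For large $n$, $H\circ\iota$ vanishes on multiples of $1^n$, so $\int\E H(\iota(\omega^{[n]}))\,\Pi'(d\omega)$ does not depend on the subsequence. It tends to $\int H\,d\Pi'$ by Lemma \ref{lem:bdry}(2) and dominated convergence, the domination being \eqref{eq:dom}. So $\Pi'$ is unique.

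\smallskip
\textbf{Step 4: uniqueness on $\{v=0\}$.} Along the subsequence (A) holds, so $T_N\P(|\log m(\bx)|>\e)\le C_\e$. Hence $\Lambda\{v<\e',\,|\log m|>\e\}\le\e'C_\e$ for all $\e'>0$. So $\Lambda$ restricted to $\{v=0\}$ is $a\delta_\fe$ for some $a\ge0$, and \eqref{eq:psi} becomes
\begin{equation}\label{eq:psi2}
\psi(\xi)=\psi_0(\bar\xi)+a\,q(\bi\xi)+\int\bigl(\phi_\xi-m^{\bi\bar\xi}\bigr)d\Pi'.
\end{equation}
Taking $\xi=(1,-1)$ determines $a$ from $\psi$ and $\Pi'$. \qed

\subsection{Proof of Theorem \ref{thm:lk}}

We have \eqref{eq:trans} with $\psi$ given by \eqref{eq:psi2}. Write
\[ \psi_0(\sigma)=\bi c\sigma-\frac b2\sigma^2+\int(e^{\bi\sigma u}-1-\bi\sigma\sin u)\,\pi_0(du). \]
Let $\pi'$ be the image of $\Pi'$ under $\log m$, restricted to $\R\setminus\{0\}$. Take a smooth $f\ge0$ with compact support away from $0$. Passing to the limit in
\[ T_N\E f(\log m(\bx))\ge T_N\E\bigl[f(\log m(\bx))\min(1,(v(\bx)/\e)^2)\bigr] \]
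and letting $\e\to0$ gives $\pi_0\ge\pi'$. Let $\Pi$ be $\Pi'$ plus the image of $\pi_0-\pi'$ under $u\mapsto(0,0,\ldots;e^u)$. Then $\Pi$ has the required integrability, $\Lambda=a\delta_\fe+v\Pi$, and \eqref{eq:psi2} is \eqref{eq:lk}.

For the converse fix $a,b,c,\Pi$. By Lemma \ref{lem:exp}, the integrand in \eqref{eq:lk} is $O(\min(1,v+\log^2m))$, locally uniformly in $\xi$. So $\psi$ is well defined and continuous. We choose finite measures $\Pi_N$ on $\Omega^\circ$ with
\[ \psi_N(\xi):=\int(\phi_\xi-1)\,d\Pi_N\to\psi(\xi). \]
To do so, restrict $\Pi$ to $\{v+\log^2m>1/N\}$. Add mass $aN^2$ at $(1/N,0,\ldots;1)$, which contributes $a\,q(\bi\xi)+o(1)$ by \eqref{eq:exp}. What is still missing is a Gaussian exponent in $\bar\xi$ with an $N$-dependent drift. We approximate it to within $1/N$ on $|\bar\xi|\le N$ by a compound Poisson exponent, using atoms at points $(0,0,\ldots;m)$.

Take integers $T_N\ge\max(N,\Pi_N(\Omega))$. Sample $\omega$ from $\Pi_N/T_N$, with the remaining mass at $\fe$, and put $\bx=\omega^{[N]}$. The first $N$ coordinates of $\ell(\omega)$ are distributed as $\ell(\bx)$, so
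\[ T_N(\E\phi_\xi(\bx)-1)=\psi_N(\xi)\to\psi(\xi). \]
If $\bx$ is admissible, Lemmas \ref{lem:sums} and \ref{lem:markov} give the limit \eqref{eq:trans}. Admissibility is automatic for $\beta=1,2,4$. If $\Pi$ is carried by $\{\omega_2=0\}$, then so is $\Pi_N$. By interlacing, $\omega^{[N]}$ then has $N-1$ coordinates equal to $\gamma$, and Proposition \ref{prop:adm} applies for every $\beta$. \qed

\subsection{Proof of Theorem \ref{thm:bm}}\label{ss:jacobi}

The sum in Lemma \ref{lem:markov} has characteristic function $\E\prod_{sT_N<\tau\le tT_N}\phi_\xi(\bx^{(\tau)})$. The product has modulus at most one. By \eqref{eq:K} and \eqref{eq:exp} it tends to $e^{(t-s)q(\bi\xi)}$ in probability. This proves the convergence.

The variable $\ell_j(\omega(t))$ is Gaussian with mean $-(j-1+1/\beta)t$ and variance $t/\theta$, so it tends to $-\infty$ in probability as $j\to\infty$. By interlacing, $e^{\ell_j}$ is at least the smallest entry of row $j$, and so is at least $\gamma$. Hence $\gamma=0$. Since $\omega(t)\in\Omega^\circ$, all $\omega_i(t)$ are positive. \qed

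\smallskip
For a $\beta$-Jacobi factor with parameters $\alpha,M$ in the notation of \cite{Ahn}, put $A=N+\alpha-1$. By \eqref{eq:ell} and the moment formula in \cite[Section 3]{Ahn}, the $e^{\ell_j}$ are independent Beta$(\theta(A-j+1),\theta M)$ variables. After multiplying the factor by $(A+M)/A$, Stirling's formula gives
\[ \log\E\phi_\xi(\bx)=\Bigl(\frac1A-\frac1{A+M}\Bigr)\bigl(q(\bi\xi)+O(1/N)\bigr) \]
uniformly in $\alpha$ and $M$. By Lemma \ref{lem:markov}, the rescaled $\beta$-Jacobi product process of \cite[Section 1.2]{Ahn} converges to the Brownian limit, with time given by the limit of $\sum_\tau(A_\tau^{-1}-(A_\tau+M_\tau)^{-1})$.

\section{The Limiting Flow}\label{sec:flow}

\subsection{Proof of Theorem \ref{thm:flow}}

By right invariance the $R_\tau$ are independent, and $R_\tau$ is distributed as the triangular factor of $X_\tau$. Fix $s<t$ and write $R=R^N_{s,t}$. The matrix $R^*R$ is distributed as $(Y^N_{s,t})^*Y^N_{s,t}$, so its law is invariant under unitary conjugation. By Section \ref{sec:edge}, its spectrum $\bz_N$ satisfies $\iota(\bz_N)\to\omega(t-s)$ in distribution.

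The block $(R^*R)^{[n]}=(R^{[n]})^*R^{[n]}$ is also invariant, with spectrum distributed as $\bz_N^{[n]}$. By Lemma \ref{lem:bdry} it converges to the invariant positive definite matrix with spectrum $\omega(t-s)^{[n]}$. The Cholesky factorization is continuous, so $R^{[n]}$ converges to a law which depends only on $\beta$, $\psi$ and $t-s$. Taking the upper left block is a homomorphism on upper triangular matrices, and disjoint windows are independent. So the $R^N_{s,t}$ converge entrywise in finite dimensional distributions. Kolmogorov's extension theorem gives a family $R_{s,t}$ with the stated properties.

We next compare $M^N_{s,t}$ with a finite block. Let $r_1,\ldots,r_N$ be the columns of $R$ and put
\[ W_n:=\frac1nR^{[n]}(R^{[n]})^*=\frac1n\sum_{j\le n}r_jr_j^*, \]
so that $W_N=M^N_{s,t}$. The Hilbert--Schmidt inner product of $r_ir_i^*$ and $r_jr_j^*$ is $|(R^*R)_{ij}|^2$. By invariance, its conditional expectation given $\bz_N$ takes one value for $i=j$ and one nonnegative value for $i\ne j$. For $k\le n\le N$, the coefficients of the $r_jr_j^*$ in $W_k-W_n$ sum to zero, and their squares sum to $1/k-1/n$. With \eqref{eq:mom} this gives
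\[ \E\bigl[\|W_k-W_n\|_{\mathrm{HS}}^2\mid\bz_N\bigr]\le\frac1k\E\bigl[|r_1|^4\mid\bz_N\bigr]\le\frac{1+1/\theta}k\,m(\bz_N)^2. \]
Since $m(\bz_N)$ is tight, for every $\e>0$ we get
\begin{equation}\label{eq:cauchy}
\lim_{k\to\infty}\ \sup_{N\ge n\ge k}\P\bigl(\|W_k-W_n\|_{\mathrm{HS}}>\e\bigr)=0.
\end{equation}

Letting $N\to\infty$ with $k,n$ fixed shows that $\frac1nR^{[n]}_{s,t}(R^{[n]}_{s,t})^*$ is Cauchy in probability. This proves (1). For fixed $k$, the matrices $W_k$ for finitely many windows converge jointly with the entries of the $R^N_{s,t}$. Taking $n=N$ in \eqref{eq:cauchy} and then $k\to\infty$ proves (2). Ordered eigenvalues are continuous in Hilbert--Schmidt norm, which gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:bflow}}

(1) The law of $R_{s,t}$ depends only on $\beta$ and $\psi$, so we may compute it for one model. Take $T_N=N$ and let $\sqrt NX_\tau$ be Ginibre matrices. By Bartlett's decomposition the entries of $R_\tau$ are independent. Those above the diagonal are centered Gaussians in $\F$ with variance $1/N$, and $\theta N(R_\tau)_{jj}^2$ is a Gamma variable of shape $\theta(N-j+1)$. Stirling's formula gives $N(\E\phi_\xi-1)\to q(\bi\xi)$, so this model has the Brownian limit. It also gives
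\[ \E(R_\tau)_{jj}=1-\frac1N\Bigl(\frac{j-1}2+\frac1{4\beta}\Bigr)+O(N^{-2}),\qquad \mathrm{Var}\,(R_\tau)_{jj}=\frac1{2\beta N}+O(N^{-2}). \]
The entries of $R_\tau^{[n]}-I$ have fourth moments $O(N^{-2})$. The diffusion approximation for Markov chains \cite[Section 11.2]{SV}, applied to each block, gives the equation.

\smallskip
(2) Write $W_{s,t,n}=\frac1nR^{[n]}_{s,t}(R^{[n]}_{s,t})^*$. Its spectrum is distributed as $\omega(t-s)^{[n]}/n$. Since $\gamma=0$, Lemma \ref{lem:bdry}(2) shows that the sum of its eigenvalues beyond the $k$th tends to zero in probability, as $n\to\infty$ and then $k\to\infty$. Together with Hilbert--Schmidt convergence this shows that $M_{s,t}$ is trace class and that $\mathrm{tr}\,W_{s,t,n}\to\mathrm{tr}\,M_{s,t}$ in probability. For positive operators these two convergences imply convergence in the trace norm $\|\cdot\|_1$.

For a fixed finitely supported vector $u$, invariance gives $\E[\,|R^N_{s,t}u|^2\mid\bz_N]=m(\bz_N)|u|^2$. Apply this to the eigenvectors of a finite self-adjoint matrix $A$, use Markov's inequality, and let $N\to\infty$. We obtain
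\[ \P\bigl(\|R_{s,t}AR_{s,t}^*\|_1>L^2\|A\|_1\bigr)\le\frac1L+\sup_N\P(m(\bz_N)>L). \]
The same bound holds for random $A$ independent of $R_{s,t}$, and the right side tends to zero as $L\to\infty$. By triangularity, $W_{r,t,n}=R_{s,t}W_{r,s,n}R_{s,t}^*$. Both $W_{r,s,n}$ and $M_{r,s}^{[n]}$ tend to $M_{r,s}$ in trace norm. Applying the bound to their difference proves (2).

\smallskip
(3) The matrices $Y^N_{t_{l-1},t_l}$ are independent and right invariant. Let $\sqrt ND^N_l$ be the diagonal matrix of singular values of the $l$th one. The singular values of the $N^{-1/2}Y^N_{t_i,t_j}$ are then jointly distributed as those of
\[ D^N_j\,(\sqrt NU_j)\,D^N_{j-1}\cdots(\sqrt NU_{i+2})\,D^N_{i+1}, \]
where the $U_l$ are independent Haar unitary matrices, independent of the $D^N_l$. Since $\gamma=0$, $D^N_l$ converges in distribution to $D_l$ in Hilbert--Schmidt norm. Each finite block of $\sqrt NU_l$ converges to that of $G_l$.

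For $V=\sqrt NU_l$ or $V=G_l$ and fixed matrices $A,B$,
\[ \E\|AVB\|_{\mathrm{HS}}^2=\|A\|_{\mathrm{HS}}^2\|B\|_{\mathrm{HS}}^2. \]
This identity defines the infinite products as limits of their truncations. It also shows that replacing every diagonal factor by its upper left $n\times n$ block changes each product by an amount tending to zero in probability as $n\to\infty$, uniformly in $N$. The truncated products converge, so the full products do as well. \qed

\end{document}
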